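\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[$\ell^2$ perturbations of reflectionless matrices]{Absolutely continuous spectrum and $\ell^2$ perturbations of reflectionless Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every half-line Jacobi matrix with bounded, nondegenerate coefficients is an $\ell^2$ perturbation of a matrix which is reflectionless on all but an arbitrarily small part of its a.c.\ spectrum. This upgrades Remling's theorem from convergence to square-summable convergence. We also prove that the reflectionless sets can be made to exhaust an open set if and only if the local Szeg\H o condition holds there. This is a local Killip--Simon theorem, with no assumption on the rest of the spectrum.
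\end{abstract}
\maketitle

\section{Introduction}

Let $J$ be the Jacobi matrix acting on $\ell^2(\mathbb N)$ by
\[
(Ju)_n=a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1},\qquad u_0=0,
\]
where $a_n>0$, $b_n\in\R$ and
\begin{equation}\label{1.1}
\sup_n\,(a_n+a_n^{-1}+|b_n|)<\infty .
\end{equation}
Write $d\mu=f(x)dx+d\mu_{\mathrm s}$ for the spectral measure of $\delta_1$. The set $\Sigma_\ac(J)=\{x\mid f(x)>0\}$, defined up to Lebesgue null sets, is the essential support of the a.c.\ spectrum. Our subject is the relation between this set and the coefficients of $J$.

The relation is expressed through two-sided Jacobi matrices. For such a matrix and $z\notin\R$, let $u^\pm$ be the solutions of $Ju=zu$ which are $\ell^2$ at $\pm\infty$. The Weyl functions
\[
m^\pm_n(z)=\mp\frac{u^\pm_{n+1}}{a_nu^\pm_n}
\]
map $\C_+$ to itself. The matrix is \emph{reflectionless} on $K\subset\R$ if
\[
m_n^+(x+i0)=-\overline{m_n^-(x+i0)}\quad\text{for a.e. }x\in K,
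\]
a condition which does not depend on $n$. Periodic and finite gap matrices are reflectionless on their spectra. Let $S$ be the left shift of coefficients. The right limits of $J$ are the entrywise limit points of $S^nJ$ as $n\to\infty$.

There is a qualitative theory, and it is completely general. It begins with the theorem of Rakhmanov and Denisov \cite{Den04} that $a_n\to1$ and $b_n\to0$ if $\sigma_{\mathrm{ess}}(J)=\Sigma_\ac(J)=[-2,2]$, and with the work of Last--Simon \cite{LS} on right limits. It culminates in Remling's theorem \cite{Rem}: every right limit of $J$ is reflectionless on $\Sigma_\ac(J)$.

There is also a quantitative theory, in which convergence is replaced by $\ell^2$ convergence. Following Deift--Killip \cite{DK}, Killip--Simon \cite{KS} proved that $\sum(a_n-1)^2+b_n^2<\infty$ if and only if $\sigma_{\mathrm{ess}}(J)=[-2,2]$, the eigenvalues obey a Lieb--Thirring bound, and $\int_{-2}^2\sqrt{4-x^2}\log f\,dx>-\infty$. This was extended to periodic spectra by Damanik--Killip--Simon \cite{DKS} and to finite gap sets by Yuditskii \cite{Yud}; Bessonov--Denisov \cite{BD} found a Szeg\H o theorem for canonical systems. Higher-order Szeg\H o theorems allow finitely many singular points; see \cite{SZ,Luk13} and the recent preprint \cite{Yan}. All of these equivalences are global: they require control of $\log f$ across the entire essential spectrum.

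On a part of the spectrum there are sufficient conditions, starting with Killip \cite{Kil}. Several of them concern the condition
\begin{equation}\label{1.2}
\sum_n|a_{n+q}-a_n|^2+|b_{n+q}-b_n|^2<\infty ,
\end{equation}
studied by Denisov \cite{Den09} and Kaluzhny--Shamis \cite{KaSh}. Breuer--Last--Simon \cite{BLS} conjectured that under \eqref{1.2}, $\Sigma_\ac(J)$ is the intersection of the spectra of the right limits. That would have been a converse to Remling's theorem in this class. Last--Lukic \cite{LL} proved that $\log f$ is integrable on closed intervals which lie inside an open band of every right limit. They also disproved the conjecture, by two matrices with the same right limits and different $\Sigma_\ac$. So the right limits are not enough, and one must ask how fast they are approached.

We show that the $\ell^2$ theory exists in the generality of Remling's theorem. Call $J$ an \emph{$\ell^2$ perturbation} of a two-sided matrix $\tilde J$ if $\tilde J$ obeys \eqref{1.1} on $\Z$ and
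\[
\sum_{n=1}^\infty|a_n-\tilde a_n|^2+|b_n-\tilde b_n|^2<\infty .
\]

\begin{thm}\label{T1}
Let $J$ obey \eqref{1.1} and let $\epsilon>0$. There is a compact set $K$ with $|\Sigma_\ac(J)\setminus K|<\epsilon$ such that $J$ is an $\ell^2$ perturbation of a matrix which is reflectionless on $K$.
\end{thm}

Nothing is assumed about the essential spectrum, the singular part of $\mu$, or the size of $f$. Being reflectionless on $K$ is preserved by shifts and limits, so Remling's theorem is recovered as $\epsilon\to0$. Theorem~\ref{T1} can be viewed as a nonlinear relative of Menshov's correction theorem \cite{Men}.

The second theorem says exactly when $K$ can contain a given interval, and in that case it provides a converse. Let $\mathcal N_R(K)$ be the set of two-sided Jacobi matrices of norm at most $R$ which are reflectionless on $K$. Fix any integer $p\ge2$ and let
\[
d(J,J')=\sum_{k\in\Z}(1+|k|)^{-p}\bigl(|a_k-a_k'|+|b_k-b_k'|\bigr).
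\]
In this formula a half-line matrix is extended by $a_n=1$, $b_n=0$ for $n\le0$.

\begin{thm}\label{T2}
Let $J$ obey \eqref{1.1} and let $U\subset\R$ be open. The following are equivalent.
\begin{enumerate}[{\rm (i)}]
\item For every compact $K\subset U$, $\int_K\log f(x)\,dx>-\infty$.
\item For every compact $K\subset U$, $J$ is an $\ell^2$ perturbation of a matrix which is reflectionless on $K$.
\item For every compact $K\subset U$ there is $R<\infty$ such that
\[
\sum_{n=1}^\infty d\bigl(S^nJ,\mathcal N_R(K)\bigr)^2<\infty .
\]
\end{enumerate}
\end{thm}

Condition (i) is the local Szeg\H o condition. Condition (iii) has the form of the condition in \cite{DKS}, with $\mathcal N_R(K)$ in the role of the isospectral torus. In \cite{DKS} the matrix may drift along the torus forever. Here, by (ii), a single reflectionless matrix always follows the drift.

\begin{remark}
Theorem~\ref{T2} says nothing at the boundary of $U$, so it does not contain the global theorems quoted above. We do not claim a converse to Theorem~\ref{T1} for sets without interior. In both theorems, $\tilde a_n$ need not be constant even if $a_n\equiv1$.
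\end{remark}

It follows that the loss of $\epsilon$ in Theorem~\ref{T1} is unavoidable.

\begin{cor}\label{C3}
There is a matrix $J$ obeying \eqref{1.1}, with $\Sigma_\ac(J)=[-2,2]$, which is not an $\ell^2$ perturbation of any matrix reflectionless on a nondegenerate interval.
\end{cor}

It also follows that periodicity is inessential in results on $\ell^2$ bounded variation. Let $X$ be a metric space and $T:X\to X$ a bijection such that, for some $C,s\in\mathbb N$,
\[
\dist(T^k\xi,T^k\xi')\le C(1+|k|)^s\dist(\xi,\xi'),\qquad k\in\Z .
\]
Let $a:X\to[C^{-1},C]$ and $b:X\to[-C,C]$ be Lipschitz, and let $J_\xi$ have coefficients $a(T^k\xi)$, $b(T^k\xi)$.

\begin{cor}\label{C4}
Suppose that every $J_\xi$ is reflectionless on the open set $U$. If $\sum_n\dist(T\xi_n,\xi_{n+1})^2<\infty$, then the matrix with $a_n=a(\xi_n)$, $b_n=b(\xi_n)$ has $\log f\in L^1_{\mathrm{loc}}(U)$.
\end{cor}

Take $X$ to consist of $q$-periodic matrices whose spectra contain $U$, take $T=S$, and let $\xi_n$ be the periodic matrix which agrees with $S^nJ$ on one period. The hypothesis is then \eqref{1.2}, and we recover the positive result of \cite{LL}. One may equally take $X$ to be a compact smooth family of finite gap isospectral tori, with $s=1$. This covers quasi-periodic coefficients whose band edges, frequencies and phases all vary and need not converge.

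Section~\ref{S2} contains a strong form of convergence to right limits. In Section~\ref{S3} we show that distant perturbations make the Weyl function perform a hyperbolic random walk, whose step size can be prescribed as a function of energy at an $\ell^2$ cost. In Section~\ref{S4} we steer this walk to prove Theorem~\ref{T1}. Sections~\ref{S5} and \ref{S6} prove Theorem~\ref{T2}, and Section~\ref{S7} proves the corollaries.

\section{Weyl functions and right limits}\label{S2}

We recall standard facts from \cite{Tes,Sim}. Both $m_n=m_n^+$ and $m_n=-m_n^-$ solve
\begin{equation}\label{2.1}
z-b_n+a_n^2m_n+m_{n-1}^{-1}=0 .
\end{equation}
The entries of $G=(J-z)^{-1}$ obey
\begin{equation}\label{2.2}
G_{nn}=\frac{-1}{a_n^2(m_n^++m_n^-)},\qquad a_nG_{n,n+1}=\frac{m_n^+}{m_n^++m_n^-}.
\end{equation}
The same formulas hold on the half-line if $u^-$ is the solution with $u^-_0=0$. There $m_0^+$ is the Borel transform of $\mu$, which we also denote by $m_J$. For a two-sided matrix,
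\begin{equation}\label{2.3}
a_0^2m_0^+=\int\frac{d\nu_+(t)}{t-z},\qquad a_0^2m_0^-=z-b_0+\int\frac{d\nu_-(t)}{t-z}.
\end{equation}
Any $b_0\in\R$ and any finite positive measures $\nu_\pm$ with infinite compact supports arise in this way from a bounded two-sided matrix. Values at real points are always boundary values from $\C_+$.

Suppose that a matrix is reflectionless on $K$. Then $\Im m_n^+>0$ a.e.\ on $K$, because $m_n^++m_n^-\ne0$ a.e. For a.e.\ $x\in K$ let $\psi(x)$ be the solution with $\psi_{n+1}=-a_nm_n^+\psi_n$, normalized by
\begin{equation}\label{2.4}
\psi_0>0,\qquad a_n\Im(\psi_n\overline{\psi_{n+1}})=1 .
\end{equation}
Then
\begin{equation}\label{2.5}
\Im m_n^+=a_n^{-2}|\psi_n|^{-2},\qquad G_{nn}=\tfrac i2|\psi_n|^2 .
\end{equation}
The functions $\Im m_n^+$ and $\Im G_{nn}$ have integrals at most $\pi$. By Cauchy--Schwarz,
\begin{equation}\label{2.6}
a_n\ge|K|/(\pi\sqrt2).
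\end{equation}

We use the pseudohyperbolic metric and the Cayley transform,
\[
\varrho(v,w)=\Bigl|\frac{v-w}{v-\bar w}\Bigr|,\qquad \mathcal C(w)=\frac{w-i}{w+i}.
\]
Note that $\mathcal C(-\bar w)=\overline{\mathcal C(w)}$ and $|\mathcal C(v)-\mathcal C(w)|\le2\varrho(v,w)$. For real $z$, the recursion \eqref{2.1} acts by isometries of $\varrho$. We often use the following fact.
\begin{itemize}
\item[(W)] If uniformly bounded holomorphic functions converge pointwise on $\C_+$, their boundary values converge weak-$*$ in $L^\infty(\R)$.
\end{itemize}

Until the end of Section~\ref{S4} we assume $|\Sigma_\ac(J)|>0$ and fix a right limit $J^{(r)}=\lim S^{n_j}J$. Its Weyl functions at $0$ are denoted $m^\pm_{(r)}$. The first assertion of the next lemma is Remling's theorem, but we need the second. The proof combines the comparison with a constant boundary condition from Breimesser--Pearson \cite{BP} and \cite{Rem} with weak convergence of products of Schur functions, in the spirit of Khrushchev \cite{Khr}.

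\begin{lemma}\label{L2.1}
$J^{(r)}$ is reflectionless on $\Sigma_\ac(J)$, and $m^+_{n_j}\to m^+_{(r)}$ in measure on $\Sigma_\ac(J)$.
\end{lemma}

\begin{proof}
Given $\eta>0$, partition $\Sigma_\ac(J)$ into countably many sets $B$, on each of which $\varrho(m_0^+(x),w)\le\eta$ for a constant $w\in\C_+$. Fix one of them. Define Herglotz functions by $l_0=-\bar w$ and $a_n^2l_n=z-b_n-l_{n-1}^{-1}$. Weyl disks shrink to points, so $l_{n_j}\to m^-_{(r)}$ and $m^+_{n_j}\to m^+_{(r)}$ on $\C_+$. On $\R$ the sequence $-\bar l_n$ solves \eqref{2.1}. Hence $\varrho(m_n^+,-\bar l_n)\le\eta$ on $B$ for all $n$. Put
\[
g_j=\mathcal C(m^+_{n_j})-\mathcal C(m^+_{(r)}),\quad h_j=\mathcal C(l_{n_j})-\mathcal C(m^-_{(r)}),\quad k=\mathcal C(m^+_{(r)})-\overline{\mathcal C(m^-_{(r)})}.
\]
Then $|g_j-\bar h_j+k|\le2\eta$ on $B$. By (W), each of $g_j$, $h_j$ and $g_jh_j$ tends weak-$*$ to zero. Expanding the square gives
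\[
\limsup_{j\to\infty}\int_B\bigl(|g_j|^2+|h_j|^2+|k|^2\bigr)dx\le4\eta^2|B|.
\]
Sum over $B$ and let $\eta\to0$.
\end{proof}

From now on $\psi$ is the solution \eqref{2.4} for $J^{(r)}$, and $\nu_\pm^{(r)}$ are its measures \eqref{2.3}.

\begin{lemma}\label{L2.2}
For any $\epsilon>0$ there is a compact $A\subset\Sigma_\ac(J)$ with $|\Sigma_\ac(J)\setminus A|<\epsilon$ such that each $\psi_n$ is continuous on $A$, the measures $\nu^{(r)}_\pm$ agree on $A$, and
\begin{equation}\label{2.7}
\sup_n\int_A|\psi_n|^{16}dx<\infty .
\end{equation}
\end{lemma}

\begin{proof}
We use Privalov's cone construction. Let $G$ be the resolvent of $J^{(r)}$. The harmonic function $\arg(G_{nn}/i)$ is bounded by $\pi/2$ and vanishes a.e.\ on $\Sigma_\ac(J)$. So its modulus is at most $\pi/2$ times the harmonic measure of $\R\setminus\Sigma_\ac(J)$, for all $n$. By the theorems of Fatou and Egorov, there are $y_0>0$ and a compact $A_0\subset\Sigma_\ac(J)$ of nearly full measure such that $|\arg(G_{nn}/i)|\le\pi/24$ on
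\[
\Omega=\{x+iy\mid \dist(x,A_0)<y<y_0\}.
\]
Thus $|G_{nn}|^8\le2\Re G_{nn}^8$ on $\Omega$.

The set $\Omega$ has finitely many components, each a Jordan domain with rectifiable boundary. If $\omega$ is the harmonic measure of a component with pole $z_0$, then
\[
\int|G_{nn}|^8d\omega\le2\Re G_{nn}^8(z_0)\le2(\Im z_0)^{-8}.
\]
By the F.~and M.~Riesz theorem, $\omega$ is equivalent to arc length. Discard the small part of $A_0$ where its density is small. By \eqref{2.5}, this gives \eqref{2.7}.

Continuity is arranged by Lusin's theorem applied to $m^+_{(r)}$. The a.c.\ parts of $\nu_\pm^{(r)}$ agree on $\Sigma_\ac(J)$, and we remove a small open set carrying their singular parts.
\end{proof}

\section{Distant perturbations and hyperbolic random walks}\label{S3}

Fix $A$ from Lemma~\ref{L2.2}. A \emph{finite perturbation} is a finitely supported real sequence $V=(\alpha_n,\beta_n)_{n\ge1}$, to be added to $(a_n,b_n)$. We write $\|V\|^2=\sum\alpha_n^2+\beta_n^2$. Whenever we add $V$ to a matrix, it will be small enough to keep the off-diagonal entries positive. For $x\in A$ let
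\[
\varrho_V(x)=\varrho\bigl(m_0^+(J^{(r)}+V;x),\,m_{(r)}^+(x)\bigr).
\]
A \emph{test function} is a bounded function $\Phi(x,w)$ on $A\times\C_+$, measurable in $x$ and continuous in $w$. Let $P_V\Phi(x,w)$ be the average of $\Phi(x,\cdot)$, with respect to hyperbolic arc length, over the circle $\{v\mid\varrho(v,w)=\varrho_V(x)\}$. This is again a test function.

That a distant perturbation acts with a random phase is familiar from sparse potentials \cite{Pea}. Lemma~\ref{L2.1} gives this for an arbitrary background.

\begin{lemma}\label{L3.1}
Let $J'$ differ from $J$ in finitely many entries, and let $J'_j$ be obtained by adding to $J'$ the translate of $V$ by $n_j$. For every test function,
\[
\lim_{j\to\infty}\int_A\Phi(x,m_{J_j'}(x))\,dx=\int_AP_V\Phi(x,m_{J'}(x))\,dx .
\]
\end{lemma}

\begin{proof}
Write $m=m_{J'}$ and $\zeta_j=(m_{J_j'}-m)/(m_{J_j'}-\bar m)$. Let $V$ be supported in $[1,L]$. For large $j$, the matrices $J$, $J'$, $J_j'$ have the same $m^+_{n_j+L}$, and by Lemma~\ref{L2.1} it converges in measure on $A$. Apply \eqref{2.1} $L$ times to reach the site $n_j$. The remaining $n_j$ steps are the same isometry for $J'$ and $J'_j$. So $|\zeta_j|\to\varrho_V$ in measure.

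Next, $\zeta_j^k\to0$ weak-$*$ on $A$ for each $k\ge1$. Indeed, consider a set on which $\varrho(m(x),w)\le\eta$ for a constant $w$. There $\zeta_j$ is within $O(\eta)$ of $(m_{J_j'}-w)/(m_{J'_j}-\bar w)$. Since $m_{J'_j}\to m$ on $\C_+$, by (W) the $k$th power of this function has a weak-$*$ limit of modulus at most $\eta$ on that set.

Thus $\zeta_j^k\bar\zeta_j^l\to\delta_{kl}\varrho_V^{2k}$ weak-$*$ for all $k,l\ge0$. These are the moments of the uniform measure on the circle of radius $\varrho_V(x)<1$. The lemma follows by polynomial approximation.
\end{proof}

The key point is that the total variance of such steps can be any function of energy.

\begin{lemma}\label{L3.2}
There is $C_A<\infty$ with the following property. For every bounded measurable $g\ge0$ on $A$ and $\eta>0$, there are finite perturbations $V_1,\dots,V_N$, each of norm less than $\eta$, such that
\[
\sum_i\|V_i\|^2\le C_A\|g\|_{L^2(A)}+\eta,\qquad
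\Bigl|\Bigl\{x\in A\Bigm| \bigl|\textstyle\sum_i\varrho_{V_i}^2-g\bigr|>\eta\Bigr\}\Bigr|<\eta .
\]
\end{lemma}

\begin{proof}
In this proof $a_n$ are the coefficients of $J^{(r)}$. Let
\[
\mathcal LV(x)=\sum_n\beta_n\psi_n(x)^2+2\alpha_n\psi_n(x)\psi_{n+1}(x).
\]
The derivative of $m_0^+(J^{(r)}+tV)$ at $t=0$ is $-\mathcal LV/(a_0\psi_0)^2$. By \eqref{2.5}, $M\varrho_{V/\sqrt M}^2\to|\mathcal LV|^2/4$ pointwise as $M\to\infty$. Replacing $V$ by $M$ copies of $V/\sqrt M$ does not change the sum of squared norms. So it suffices to approximate $g$ in $L^1(A)$ by sums $\sum|\mathcal LV_i|^2$ at the stated cost.

\emph{Wave packets.} Fix $E\in A$ and a large integer $L$. Let $\Gamma=\sum_{n=2}^L|\psi_n(E)|^2$; by \eqref{2.4}, $\Gamma\ge cL$. Let $u$ be one of $\Re\psi(E)$, $\Im\psi(E)$, chosen so that $\sum_{n=2}^Lu_n^2\ge\Gamma/2$. With $\chi_n$ the indicator of $[2,L]$, define $V_{E,L}$ by
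\[
2\alpha_n=a_n(\chi_nu_n^2-\chi_{n+1}u_{n+1}^2),\qquad
\beta_n=\chi_n(a_{n-1}u_{n-1}u_n-a_nu_nu_{n+1}).
\]
This is a truncated infinitesimal double commutation; compare \cite{GT}. The Wronskian $W_n=a_n(u_n\psi_{n+1}(x)-u_{n+1}\psi_n(x))$ obeys $W_n-W_{n-1}=(x-E)u_n\psi_n(x)$. Expanding the products shows that $\mathcal LV_{E,L}(x)=\sum_{n=2}^Lu_n\psi_n(x)(W_n+W_{n-1})$. This sum telescopes:
\begin{equation}\label{3.1}
\mathcal LV_{E,L}(x)=\frac{W_L^2-W_1^2}{x-E}=(W_L+W_1)\sum_{n=2}^Lu_n\psi_n(x).
\end{equation}

Put $k_L(E,x)=L^{-1}|\mathcal LV_{E,L}(x)|^2$ and
\[
Q_L=\frac1L\sum_{n=1}^{L+1}|\psi_n|^4+\sum_{n\in\{1,2,L,L+1\}}|\psi_n|^4 .
\]
By \eqref{2.7}, $Q_L$ is bounded in $L^4(A)$. We restrict $L$ to a subsequence along which $Q_L$ has a weak limit $Q$. Clearly
\begin{equation}\label{3.2}
L^{-1}\|V_{E,L}\|^2\le C_1Q_L(E).
\end{equation}
Use Cauchy--Schwarz for $|x-E|\le1/L$ and \eqref{3.1} otherwise. This gives
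\[
k_L(E,x)\le C\,Q_L(E)Q_L(x)\frac{L}{1+L^2(x-E)^2}.
\]
By Cauchy--Schwarz and continuity of translations in $L^2$, every $h\in L^\infty(A)$ therefore obeys
\begin{equation}\label{3.3}
\lim_{L\to\infty}\int_A\int_Ak_L(E,x)\,|h(x)-h(E)|\,dx\,dE=0 .
\end{equation}

\emph{A lower bound.} Let $x\in A$ and $|x-E|\le\delta/\Gamma$. By variation of constants, write
\[
\psi_j(x)=p_n\psi_j(E)+q_n\overline{\psi_j(E)},\qquad j=n,\,n+1.
\]
The coefficients $p_n,q_n$ are multiples of Wronskians. From $n-1$ to $n$ they change by at most $|x-E||\psi_n(E)|^2(|p_{n-1}|+|q_{n-1}|)$. By continuity on $A$, $(p_1,q_1)\to(1,0)$ and $|W_1|\to1$ uniformly as $L\to\infty$. So for a small absolute constant $\delta$ and large $L$, Gronwall's inequality gives
\[
|\psi_n(x)-\psi_n(E)|\le\tfrac14|\psi_n(E)|,\qquad 2\le n\le L.
\]
It follows that $|\sum_{n=2}^Lu_n\psi_n(x)|\ge\Gamma/4$ and $|W_L-W_1|\le2\delta$. By \eqref{3.1}, $|\mathcal LV_{E,L}(x)|\ge\Gamma/4$. Hence there is $c_1>0$ such that, at every density point $E$ of $A$,
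\begin{equation}\label{3.4}
\liminf_{L\to\infty}\int_Ak_L(E,x)\,dx\ge c_1 .
\end{equation}

\emph{Duality.} Let $\mathcal K\subset L^1(A)\times\R$ be the convex cone of pairs $(\sum|\mathcal LV_i|^2,t)$ with finitely many $V_i$ and $t\ge\sum\|V_i\|^2$. Put $C_2=C_1/c_1$. It suffices to show that $(g,C_2\int gQ)$ lies in the closure of $\mathcal K$.

If not, the Hahn--Banach theorem gives a real $h\in L^\infty(A)$ and $\lambda\ge0$ with
\[
\int h|\mathcal LV|^2\le\lambda\|V\|^2\ \text{ for all }V,\qquad \int hg>\lambda C_2\int gQ .
\]
The set $B=\{h>\lambda C_2Q\}$ has positive measure, and $h>0$ on it. Apply the first inequality to $V_{E,L}$, divide by $L$ and integrate over $E\in B$. By \eqref{3.2}--\eqref{3.4} and Fatou's lemma, $c_1\int_Bh\le\lambda C_1\int_BQ$. This contradicts the definition of $B$.
\end{proof}

Finally, we need a fact about the walk itself. For $w\in\C_+$ let $\theta(w)=\arg w-\pi/2$. Given $w_0$ and radii $\varrho_1,\dots,\varrho_N$, choose $w_i$ uniformly on the circle $\varrho(\cdot,w_{i-1})=\varrho_i$. Put $s=\sum\varrho_i^2$.

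\begin{lemma}\label{L3.3}
There are absolute constants $\tau,\kappa\in(0,1)$ such that, if $|\theta(w_0)|\le1/2$, then along any sequence of such walks from $w_0$ with $s\to\tau\theta(w_0)^2$,
\[
\limsup\E|\theta(w_N)|^{1/2}\le\kappa|\theta(w_0)|^{1/2}.
\]
\end{lemma}

\begin{proof}
The function $\theta$ is harmonic, and its hyperbolic gradient has length $\cos\theta$. So $\theta(w_i)$ is a martingale with increments $O(\varrho_i)$. This settles the case $\theta(w_0)=0$.

Otherwise let $Y=\theta(w_N)/\theta(w_0)-1$. Then $\E Y=0$, and $\E Y^4\le C\tau^2$ by Azuma's inequality. By Parseval's identity on the circle, the conditional variance of the $i$th increment is at least $2\varrho_i^2\cos^2\theta(w_{i-1})$. For small $\tau$, Chebyshev's inequality gives $|\theta(w_{i-1})|\le1$ with probability at least $1/2$. So $\E Y^2\ge c\tau$. For a suitable $C$ and all real $y$,
\[
|1+y|^{1/2}\le1+y/2-y^2/16+Cy^4 .
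\]
Thus $\E|1+Y|^{1/2}\le1-c\tau/16+C'\tau^2$, which is less than $1$ for small $\tau$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S4}

Being reflectionless is a pair of real conditions. We satisfy one of them by mirroring the spectral measure near $A$, and the other by steering the walk.

Let $a_0,b_0$ be the coefficients of $J^{(r)}$ at $0$. Let $\chi:\R\to[0,1]$ be continuous and equal to $1$ near $A$. To a half-line matrix $J'$ with spectral measure $\mu'$, associate the measure
\[
\nu_-=a_0^2\chi\mu'+(1-\chi)\nu_-^{(r)}
\]
and the Herglotz function $m^-_{J'}$ which it defines through \eqref{2.3}. On $A$ we have $m^-_{J'}=m_{J'}+2h_{J'}$, where
\[
2a_0^2h_{J'}(x)=x-b_0+\int\frac{1-\chi(t)}{t-x}\,d(\nu^{(r)}_--a_0^2\mu')(t).
\]
The function $h_{J'}$ is real. Under bounded entrywise convergence of $J'$, it converges uniformly on $A$. Put $\theta_{J'}=\theta(m_{J'}+h_{J'})$. Wherever $\Im m_{J'}>0$ on $A$,
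\begin{equation}\label{4.1}
\varrho\bigl(m_{J'},-\overline{m^-_{J'}}\bigr)=|\sin\theta_{J'}| .
\end{equation}

\emph{The initial step.} Fix a small $\delta>0$. First let $J'$ be the restriction of $J^{(r)}$ to $\mathbb N$. Then $a_0^2(m^-_{J'}-m^-_{(r)})$ is the Borel transform of $\chi(\nu_+^{(r)}-\nu_-^{(r)})$. By Lemma~\ref{L2.2}, the total variation of this measure tends to zero as the support of $\chi$ shrinks to $A$. By Kolmogorov's weak type inequality, its Borel transform then tends to zero in measure. Since $J^{(r)}$ is reflectionless on $A$, we can fix $\chi$ so that $\int_A|\theta_{J'}|^{1/2}<\delta$.

By Lemma~\ref{L2.1}, the same inequality holds for the restriction $J_0$ of $S^{n_j}J$ to $\mathbb N$, if $j$ is large. Fix such a $J_0$ and put $A_0=A$. The results of Section~\ref{S3} apply to $J_0$, with the same $J^{(r)}$, $A$ and $C_A$.

\emph{The inductive step.} Suppose that $J_k$ differs from $J_0$ in finitely many entries, $A_k\subset A$, and
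\begin{equation}\label{4.2}
\int_{A_k}|\theta_{J_k}|^{1/2}dx<\delta\kappa^k .
\end{equation}
Let $A_{k+1}=\{x\in A_k\mid|\theta_{J_k}|\le1/2\}$ and $g=\tau\theta_{J_k}^21_{A_{k+1}}$. Then
\begin{equation}\label{4.3}
|A_k\setminus A_{k+1}|\le2\delta\kappa^k,\qquad\|g\|_{L^2}^2<\delta\kappa^k .
\end{equation}
For $t\ge0$ define the test function
\[
\Phi_t(x,w)=1_{A_{k+1}}(x)\max_{-t\le t'\le t}|\theta(w+h_{J_k}(x)+t')|^{1/2}.
\]
Apply Lemma~\ref{L3.2} to $g$ along a sequence $\eta\to0$ for which $\sum\varrho_{V_i}^2\to g$ a.e. Real translations are isometries, so Lemma~\ref{L3.3} applies at a.e.\ $x\in A_{k+1}$. By Fatou's lemma we obtain $V_1,\dots,V_N$ with $\sum\|V_i\|^2\le C_A(\delta\kappa^k)^{1/2}$ and
\[
\int_AP_{V_1}\cdots P_{V_N}\Phi_t(x,m_{J_k}(x))\,dx<\delta\kappa^{k+1}
\]
for $t=0$. By dominated convergence, this also holds for some $t>0$.

Now add translates of $V_1,\dots,V_N$ to $J_k$, one at a time. At the $i$th addition, use Lemma~\ref{L3.1} with the test function $P_{V_{i+1}}\cdots P_{V_N}\Phi_t$ to preserve the strict inequality. The resulting matrix $J_{k+1}$ obeys
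\[
\int_A\Phi_t(x,m_{J_{k+1}}(x))\,dx<\delta\kappa^{k+1}.
\]
We can take the translates disjoint, and so distant that $|h_{J_{k+1}}-h_{J_k}|\le t$ on $A$. Then \eqref{4.2} holds for $k+1$, and the coefficients have changed by at most $C_A^{1/2}(\delta\kappa^k)^{1/4}$ in $\ell^2$. For small $\delta$ the sum of these changes is less than $\frac12\inf a_n$, so the construction continues indefinitely.

\emph{The limit.} The coefficients of $J_k-J_0$ converge in $\ell^2$. Call the limiting matrix $J_\infty$. By \eqref{4.3}, the set $A_\infty=\bigcap A_k$ has $|A\setminus A_\infty|\le2\delta/(1-\kappa)$. By \eqref{4.1} and \eqref{4.2},
\[
\mathcal C(m_{J_k})-\overline{\mathcal C(m^-_{J_k})}\to0\quad\text{in measure on }A_\infty .
\]
Both Herglotz functions converge on $\C_+$. By (W), $m_{J_\infty}=-\overline{m^-_{J_\infty}}$ a.e.\ on $A_\infty$.

In particular, the measure $\nu_-$ associated with $J_\infty$ has an a.c.\ part, and so has infinite support. By \eqref{2.3}, $J_\infty$ extends to a bounded two-sided matrix which is reflectionless on $A_\infty$. By \eqref{2.6}, this matrix obeys \eqref{1.1}. Shift it back by $n_j$. Then $J$ is an $\ell^2$ perturbation of it. Since $|\Sigma_\ac(J)\setminus A|$ and $\delta$ are arbitrarily small, a compact subset of $A_\infty$ serves as $K$. \qed

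\section{Estimates for approximate Weyl functions}\label{S5}

We turn to Theorem~\ref{T2}. Write $z=x+iy$ and $F^*(z)=\overline{F(\bar z)}$. For compact $K\subset\R$ and $0<r\le1$, let
\[
D_r=\{z\mid\dist(x,K)<r,\ |y|<r\}.
\]
For a half-line or two-sided matrix, put $\hat m_n=m_n^+$ on $\C_+$ and $\hat m_n=-m_n^-$ on $\C_-$. This sequence solves \eqref{2.1}, and on $D_r\setminus\R$,
\begin{equation}\label{5.1}
\Im\hat m_n\ge c|y|,\qquad|\hat m_n|^{\pm1}\le C/|y|.
\end{equation}

We call holomorphic functions $w_n$ on $D_r$ \emph{approximate Weyl functions} if they take values in one compact subset of $\C_+$ and the errors
\[
e_n=z-b_n+a_n^2w_n+w_{n-1}^{-1},\qquad\epsilon_n=\sup_{D_r}|e_n|
\]
obey $\epsilon:=(\sum\epsilon_n^2)^{1/2}<\infty$. They play the part of the eigenvectors of $q$-step transfer matrices in \cite{Den09,KaSh,LL}. Constants below may depend on the compact subset, on $K$ and on the bound \eqref{1.1}.

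\begin{lemma}\label{L5.1}
Let $s\in\mathbb N$.
\begin{enumerate}[{\rm (a)}]
\item If $F$ is holomorphic on $D_r\cap\C_+$ and $|F|\le y^{-s}$, then $F(x+i0)$ exists as a distribution. For $\chi$ supported in a fixed compact subset of $D_r\cap\R$, $|\langle F,\chi\rangle|\le C\|\chi\|_{C^{s+1}}$. Under this bound, pointwise convergence of $F$ implies convergence of the distributions.
\item If $F$ is holomorphic on $D_r\setminus\R$, $|F|\le|y|^{-s}$, and its two boundary distributions agree, then $F$ extends holomorphically to $D_r$.
\item If $F$ is holomorphic on $D_r$ and $|F|\le|y|^{-s}$, then $|F|\le C(s,r-r')$ on $D_{r'}$ for $r'<r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are standard \cite[Section 3.1]{Hor}. For (c), apply the maximum principle to $((z-x_0)^2-t^2)^sF(z)$ on disks $|z-x_0|\le t$ with $x_0\in\R$.
\end{proof}

\begin{lemma}\label{L5.2}
Let $w_n$ be holomorphic on $D_r$, with values in one compact subset of $\C_+$. If $|w_n-\hat m_n|\le\eta_n|y|^{-s}$ for large $n$, with $\eta\in\ell^2$, then $w_n$ are approximate Weyl functions on $D_{r/2}$.
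\end{lemma}

\begin{proof}
Subtract \eqref{2.1} from $e_n$ and use \eqref{5.1}. This gives $|e_n|\le C(\eta_n+\eta_{n-1})|y|^{-s-1}$. Now apply Lemma~\ref{L5.1}(c).
\end{proof}

Conversely, off the real axis, approximate Weyl functions stay close to exact solutions.

\begin{lemma}\label{L5.3}
Let $w_n$ be approximate Weyl functions and $z\in D_r\setminus\R$. Let $m_n\in\C_+$ solve \eqref{2.1} with $|m_n|^{\pm1}\le C/|y|$. Assume either that $n$ runs over $\Z$, or that $y>0$, $0\le n\le N$ and $m_N=w_N(z)$. Then
\[
\Bigl(\sum_n\varrho(m_n,w_n(z))^2\Bigr)^{1/2}\le C\epsilon|y|^{-3}.
\]
\end{lemma}

\begin{proof}
Put $\varrho_n=\varrho(m_n,w_n)$. Let $y>0$, $v=a_n^2m_n$ and $w=a_n^2w_n$. We have $|v-\bar w|\le C/y$ and $|v-\bar w+2iy|^2\ge|v-\bar w|^2+cy$. Hence
\[
\varrho(v+z-b_n,\,w+z-b_n)\le(1-cy^3)\varrho_n .
\]
The two points on the left are $-m_{n-1}^{-1}$ and $-w_{n-1}^{-1}+e_n$. So $\varrho_{n-1}\le(1-cy^3)\varrho_n+C\epsilon_n$.

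For $y<0$, apply the same argument to $v=-m_{n-1}^{-1}$ and $w=-w_{n-1}^{-1}$, translated by $b_n-z$. It gives $\varrho_n\le(1-c|y|^3)\varrho_{n-1}+C\epsilon_n$. In either case, iterate, using $\varrho_n\le1$, and apply Young's inequality.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S6}

The implication (ii)$\Rightarrow$(iii) is Young's inequality; the sites to the left of the origin contribute $O(1/n)$ to $d(S^nJ,S^n\tilde J)$. We complete the proof by showing that each of (i) and (iii) implies the following condition, and that it implies (i) and (ii).
\begin{itemize}
\item[(A)] For every compact $K\subset U$, $J$ has approximate Weyl functions $w_n$, $n\ge0$, on some $D_r$.
\end{itemize}

\begin{prop}
{\rm (iii)} implies {\rm (A)}.
\end{prop}

\begin{proof}
Regard $J$ as two-sided. Let $K'\subset U$ be a compact neighborhood of $K$. Choose $J^{[n]}\in\mathcal N_R(K')$ so that $\eta_n=d(S^nJ,J^{[n]})$ is in $\ell^2$. By \eqref{2.6}, these matrices obey \eqref{1.1} uniformly.

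Let $w_n$ be the function $\hat m_0$ of $J^{[n]}$. Its Cayley transform is bounded and has matching boundary values on $K'$. So $w_n$ is a holomorphic map from $\C_+\cup\operatorname{int}K'\cup\C_-$ to $\C_+$. By \eqref{5.1} and the Schwarz--Pick lemma, all $w_n$ map $D_r$ into one compact set if $r$ is small.

The half-line resolvents obey the Combes--Thomas bound $|G_{kl}|\le C|y|^{-1}e^{-c|y||k-l|}$. With the resolvent identity, this gives $|w_n-\hat m_n|\le C\eta_n|y|^{-p-2}$. Lemma~\ref{L5.2} applies.
\end{proof}

The next proof rests on the observation that the logarithmic integral is bounded above and has a bounded Hessian in $\ell^2$. So wherever it is finite, its gradient is in $\ell^2$.

\begin{prop}
{\rm (i)} implies {\rm (A)}.
\end{prop}

\begin{proof}
Let $P_n=G_{nn}$ and $Q_n=a_nG_{n,n+1}-\frac12$. Let $V=(\alpha_n,\beta_n)$ be supported in $[1,N-1]$, with $\|V\|\le\frac12\inf a_n$. Primes refer to $J+V$. On $\C_+$ define
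\begin{align*}
\Delta&=\sum_{n=1}^N\bigl(\log(a_n'm^{+\prime}_{n-1})-\log(a_nm^+_{n-1})\bigr)\\
&=\sum_n\log(1+\alpha_n/a_n)-\log\det(1+VG).
\end{align*}
The second equality is Gaussian elimination. The second derivative of $\log\det(1+tVG)$ in $t$ is $-\tr\bigl((V(J+tV-z)^{-1})^2\bigr)$. So for $0<y\le1$,
\begin{equation}\label{6.1}
\Bigl|\Delta+\sum_n(\beta_nP_n+2\alpha_nQ_n/a_n)\Bigr|\le Cy^{-2},
\end{equation}
uniformly in $V$.

On $\R$, \eqref{2.1} gives $\Im m^+_{n-1}=|a_nm^+_{n-1}|^2\Im m^+_n$. Hence $2\Re\Delta=\log f'-\log f$ a.e.\ on $U$. Logarithms of Herglotz functions take their boundary values in $L^1_{\mathrm{loc}}$, so this also holds in the sense of distributions. Let $K'\subset U$ be a compact neighborhood of $K$, and let $\chi\ge0$ be smooth and supported in $K'$. By (i) and $\int f'\le1$, we have $\Re\langle\Delta,\chi\rangle\le C\|\chi\|_\infty$. Combine this with \eqref{6.1} and Lemma~\ref{L5.1}(a), and take the supremum over $V$. We obtain
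\begin{equation}\label{6.2}
\sum_n|\langle\Re P_n,\chi\rangle|^2+|\langle\Re Q_n,\chi\rangle|^2\le C\|\chi\|_{C^3}^2 .
\end{equation}

Fix a smooth $\chi_1$ supported in the interior of $K'$ and equal to $1$ near $K$. By taking linear combinations of nonnegative functions, \eqref{6.2} extends to $\chi=\chi_1e^{i\xi x}$. Integrate it against $(1+\xi^2)^{-4}d\xi$. This shows that
\[
\eta_n=\|\chi_1\Re P_n\|_{H^{-4}}+\|\chi_1\Re Q_n\|_{H^{-4}}
\]
is in $\ell^2$.

Put $\hat P_n=\operatorname{sgn}(y)P_n$ and $\hat Q_n=\operatorname{sgn}(y)Q_n$. By \eqref{2.2},
\[
\hat m_n=-\frac{\hat Q_n+1/2}{a_n^2\hat P_n}
\]
in both half-planes. The jumps of $\hat P_n$ and $\hat Q_n$ across $\R$ are $2\Re P_n$ and $2\Re Q_n$. Subtract the Cauchy integrals of $\chi_1$ times these jumps. By Lemma~\ref{L5.1}(b), we get functions $\tilde P_n,\tilde Q_n$, holomorphic on some $D_r$, with
\[
|\tilde P_n-\hat P_n|+|\tilde Q_n-\hat Q_n|\le C\eta_n|y|^{-5}.
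\]

In the rest of the proof we decrease $r$ as needed. By Lemma~\ref{L5.1}(c), $\tilde P_n$ and $\tilde Q_n$ are uniformly bounded. Since $\Im\hat P_n\ge c|y|$, every limit function of $\tilde P_n$ has positive imaginary part off $\R$, and so everywhere. Thus $\Im\tilde P_n\ge c$ for large $n$. For such $n$ put
\[
w_n=-\frac{\tilde Q_n+1/2}{a_n^2\tilde P_n},
\]
and put $w_n=i$ otherwise. For large $n$ the $w_n$ are uniformly bounded and $|w_n-\hat m_n|\le C\eta_n|y|^{-6}$. The same limit argument, with \eqref{5.1}, gives $\Im w_n\ge c$. Lemma~\ref{L5.2} applies.
\end{proof}

The next step follows the pattern of \cite{Kil,Den09,LL}: truncate, estimate in the upper half-plane, and use semicontinuity of entropy.

\begin{prop}
{\rm (A)} implies {\rm (i)}.
\end{prop}

\begin{proof}
Fix $N$. For $z\in D_r$ with $y\ge0$, put $m_N=w_N$ and define $m_{N-1},\dots,m_0\in\C_+$ by \eqref{2.1}. For real $z$ let
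\[
\mathcal E_n=-\log\bigl(1-\varrho(m_n,w_n)^2\bigr)=\log\frac{|m_n-\bar w_n|^2}{4\Im m_n\Im w_n}.
\]
The isometry which takes $m_{n-1}$ to $m_n$ takes $w_{n-1}$ to $w_n-e_n/a_n^2$. Therefore
\begin{align*}
\mathcal E_{n-1}-\mathcal E_n&=\log\Bigl|1+\frac{\bar e_n}{a_n^2(m_n-\bar w_n)}\Bigr|^2-\log\Bigl(1-\frac{\Im e_n}{a_n^2\Im w_n}\Bigr)\\
&\le2\Re F_n+C\epsilon_n^2,
\end{align*}
where
\[
F_n=\frac{e_n^*}{a_n^2}\Bigl(\frac1{m_n-w_n^*}-\frac1{w_n-w_n^*}\Bigr).
\]
The function $F_n$ is holomorphic for $y>0$ and continuous up to $\R$, and $|F_n|\le C\epsilon_n\varrho(m_n,w_n)$. By Lemma~\ref{L5.3}, $|\sum_{n=1}^NF_n|\le Cy^{-3}$ uniformly in $N$.

Take $0\le\chi\in C_c^\infty(D_r\cap\R)$ equal to $1$ on $K$. We have $\mathcal E_N=0$ and $\mathcal E_0\ge-\log\Im m_0-C$. So Lemma~\ref{L5.1}(a) gives $\int\chi\log\Im m_0\,dx\ge-C$, uniformly in $N$.

As $N\to\infty$, $m_0\to m_J$ for $y>0$, and $|m_0|\le1/y$. So $\Im m_0\,dx\to\pi\,d\mu$ vaguely on $D_r\cap\R$. Relative entropy is weakly upper semicontinuous \cite[Theorem 2.2.3]{Sim}, so $\int\chi\log f\,dx>-\infty$.
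\end{proof}

It remains to turn approximate Weyl functions into exact ones. We use a Newton iteration on shrinking domains, as in KAM theory. Its inductive step is the following.

\begin{lemma}\label{L6.4}
Let a two-sided matrix obey \eqref{1.1} and have approximate Weyl functions $w_n$, $n\in\Z$, on $D_r$, with error $\epsilon$. Let $0<\delta\le r/2$ and let $\delta^{-11}\epsilon$ be small enough. There are real $\alpha_n,\beta_n$ and holomorphic $v_n$ on $D_{r-\delta}$ with
\[
\sum_n\bigl(\alpha_n^2+\beta_n^2+\sup|v_n|^2\bigr)\le C\delta^{-22}\epsilon^2
\]
such that replacing $a_n^2,b_n,w_n$ by $a_n^2+\alpha_n$, $b_n+\beta_n$, $w_n+v_n$ gives error at most $C\delta^{-22}\epsilon^2$ on $D_{r-\delta}$. The constants are uniform for $r$ bounded away from zero.
\end{lemma}

\begin{proof}
\emph{A solution off the axis.} Let $\xi_n=\hat m_n-w_n$. By Lemma~\ref{L5.3}, $\|\xi(z)\|_{\ell^2}\le C\epsilon|y|^{-4}$. By \eqref{2.1},
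\begin{equation}\label{6.3}
a_n^2\xi_n-w_{n-1}^{-2}\xi_{n-1}=-e_n+O(|\xi_{n-1}|^2/|y|).
\end{equation}
We must remove the jump of $\xi_n$ across $\R$ by changing only the real numbers $a_n,b_n$. To do so, we lift \eqref{6.3} to quadratic polynomials in an auxiliary variable $w$. For $q_n(z,w)=q_{n,0}(z)+q_{n,1}(z)w+q_{n,2}(z)w^2$, define
\[
(\mathcal Dq)_n=a_n^2q_n-q_{n-1,0}\,l_n^2-q_{n-1,1}\,l_n-q_{n-1,2},\qquad l_n=b_n-z-a_n^2w .
\]
Equivalently, $(\mathcal Dq)_n=a_n^2q_n-l_n^2q_{n-1}(z,1/l_n)$. Norms of polynomials and the operation $*$ are taken coefficientwise. Note that $\mathcal D$ commutes with $*$.

Let $Y_n=(w-w_n^*)^2/(w_n-w_n^*)^2$. The definition of $e_n$ gives
\begin{align*}
1-w_{n-1}^*l_n&=a_n^2w_{n-1}^*(w-w_n^*)+O(\epsilon_n),\\
w_{n-1}-w^*_{n-1}&=a_n^2w_{n-1}w_{n-1}^*(w_n-w_n^*)+O(\epsilon_n).
\end{align*}
So $l_n^2Y_{n-1}(z,1/l_n)=w_{n-1}^{-2}Y_n+O(\epsilon_n)$. Take $q_n=\xi_nY_n+\xi_n^*Y_n^*$. Then $q^*=q$, and \eqref{6.3} gives
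\begin{equation}\label{6.4}
(\mathcal Dq)_n=-e_nY_n-e_n^*Y_n^*+R_n,\qquad\|R(z)\|_{\ell^2}\le C\epsilon^2|y|^{-9}.
\end{equation}

\emph{Removing the jump.} Choose a cutoff
\[
\chi(x+iy)=\chi_2(y)\sum_{j=0}^9\chi_1^{(j)}(x)\frac{(iy)^j}{j!}
\]
with $\chi_1,\chi_2$ real and $\chi_2$ even. We can make it compactly supported in $D_r$ and equal to $1$ on $D_{r-\delta/2}$, with $|\bar\partial\chi|\le C\delta^{-10}|y|^9$. For $z\in D_{r-\delta}$ put
\[
\mathcal PF(z)=\frac1\pi\int\frac{\bar\partial\chi(\zeta)F(\zeta)}{z-\zeta}\,d^2\zeta,\qquad
\Lambda(F)=\frac1\pi\int\bar\partial\chi(\zeta)F(\zeta)\,d^2\zeta .
\]
The function $\mathcal PF$ is holomorphic. By the Cauchy--Pompeiu formula, $\mathcal PF=F$ if $F$ is holomorphic on $D_r$. Since $\chi^*=\chi$, the number $\Lambda(F)$ is real if $F^*=F$. By Minkowski's inequality,
\begin{equation}\label{6.5}
\bigl\|\sup|\mathcal PF_n|+|\Lambda(F_n)|\bigr\|_{\ell^2}\le C\delta^{-11}\sup_{z\in D_r\setminus\R}|y|^9\|F(z)\|_{\ell^2}.
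\end{equation}

Let $\gamma_n=\Lambda(q_{n,0})$. Since $l_n(\zeta,w)-l_n(z,w)=z-\zeta$,
\[
(\mathcal P\mathcal Dq-\mathcal D\mathcal Pq)_n=\gamma_{n-1}(z+2a_n^2w-2b_n)+\Lambda(\zeta q_{n-1,0}-q_{n-1,1}).
\]
The term $\gamma_{n-1}z$ is cancelled by passing to $\tilde q_n=\mathcal Pq_n+\gamma_nw$. Indeed, by \eqref{6.4},
\begin{equation}\label{6.6}
(\mathcal D\tilde q)_n=-e_nY_n-e_n^*Y_n^*+\mathcal PR_n+\beta_n-\alpha_nw,
\end{equation}
with the real constants
\[
\alpha_n=a_n^2(\gamma_{n-1}-\gamma_n),\qquad\beta_n=b_n\gamma_{n-1}+\Lambda(q_{n-1,1}-\zeta q_{n-1,0}).
\]

Put $v_n(z)=\tilde q_n(z,w_n(z))$. The bound on $\alpha_n,\beta_n,v_n$ follows from \eqref{6.5}. Evaluate \eqref{6.6} at $w=w_n(z)$, where $Y_n=1$, $Y_n^*=0$ and $l_n=w_{n-1}^{-1}-e_n$. We find that the suprema over $D_{r-\delta}$ of
\[
e_n-\beta_n+\alpha_nw_n+a_n^2v_n-w_{n-1}^{-2}v_{n-1}
\]
have $\ell^2$ norm at most $C\delta^{-11}\epsilon^2$. The new error differs from this expression by $\alpha_nv_n+O(|v_{n-1}|^2)$.
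\end{proof}

\begin{prop}
{\rm (A)} implies {\rm (ii)}.
\end{prop}

\begin{proof}
Decrease $r$. By Montel's theorem, choose $n_j\to\infty$ so that $S^{n_j}J\to J^{(r)}$ and $w_{n_j+k}\to w_k^{(r)}$ uniformly on $D_r$ for each $k\in\Z$. The limiting data have error zero. Keep $a_n,b_n$ for $n>n_j$ and $w_n$ for $n\ge n_j$. At all other $n\in\Z$, use the limiting data shifted by $n_j$. This gives two-sided data with uniform bounds, whose error tends to zero as $j\to\infty$.

Apply Lemma~\ref{L6.4} repeatedly, with $\delta_k=2^{-k-2}r$ for $k\ge0$. The errors obey $\epsilon^{(k+1)}\le C\delta_k^{-22}(\epsilon^{(k)})^2$. For large $j$ they tend to zero superexponentially, and $\sum\delta_k^{-11}\epsilon^{(k)}$ is as small as we wish. So the bounds which determine the constants persist, and the iteration converges.

The limit is a matrix $\tilde J$, of which $J$ is an $\ell^2$ perturbation, with approximate Weyl functions $\tilde w_n$ of error zero on $D_{r/2}$. By Lemma~\ref{L5.3}, $\tilde w_n$ is the function $\hat m_n$ of $\tilde J$. Its continuity across $K$ says that $\tilde J$ is reflectionless on $K$.
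\end{proof}

This completes the proof of Theorem~\ref{T2}.

\section{Proofs of Corollaries~\ref{C3} and \ref{C4}}\label{S7}

\begin{proof}[Proof of Corollary~\ref{C3}]
Let $\{x_j\}$ be dense in $[-2,2]$, and let $d\mu=f\,dx$ be the probability measure on $[-2,2]$ with
\[
f(x)=c\exp\Bigl(-\sum_j4^{-j}|x-x_j|^{-1}\Bigr).
\]
The series converges a.e., because $\sum2^{-j}|x-x_j|^{-1/2}$ is integrable. So $\Sigma_\ac(J)=[-2,2]$, and \eqref{1.1} holds by the Rakhmanov--Denisov theorem. However, $\log f$ is not integrable on any interval. Apply Theorem~\ref{T2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C4}]
Let $\eta_n=\dist(T\xi_n,\xi_{n+1})$ for $n\ge1$, and $\eta_n=0$ otherwise. For $n+k\ge1$, telescoping gives
\[
\dist(T^k\xi_n,\xi_{n+k})\le C(1+|k|)^s\sum_{|j|\le|k|}\eta_{n+j}.
\]
With $p=s+3$, it follows that
\[
d(S^nJ,J_{\xi_n})\le C\sum_{j\in\Z}(1+|j|)^{-2}\eta_{n+j}+Cn^{-2}.
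\]
The right side is in $\ell^2$, so condition (iii) of Theorem~\ref{T2} holds.
\end{proof}

\end{document}
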